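\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\uu}{\langle u\rangle}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}

\title{Evaporative cooling for the hard sphere Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a gas of hard spheres in a potential well of depth $D$, from which every particle that reaches the rim is removed. Under explicit non-degeneracy conditions on the well, we prove that the Boltzmann equation has a global solution for all initial data close to a cold Maxwellian. Its temperature is asymptotic to $D/\log t$, and most of its mass concentrates into a Dirac mass at the bottom of the well as $t\to\infty$. The proof combines short-time existence, a conditional upper bound and a conditional trend to equilibrium, along a family of Maxwellians none of which solves the problem.
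\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the Boltzmann equation in a potential well with an absorbing rim:
\begin{equation}\label{e:boltzmann}
\begin{cases}
\partial_t F+v\cdot\nabla_xF-\nabla\phi(x)\cdot\nabla_vF=Q(F,F), & (x,v)\in \cO:=\Omega\times\R^3,\\
F=0, & x\in\partial\Omega,\ v\cdot n(x)<0.
\end{cases}
\end{equation}
The unknown $F(t,x,v)$ is nonnegative and $\phi:\R^3\to\R$ is smooth. The domain $\Omega$ is a bounded connected component of $\{\phi<D\}$ for some $D>0$, and $n$ is its outer normal. The collision operator is that of hard spheres, $Q(F,G)=Q^+(F,G)-\nu[F]G$, where
\[
Q^+(F,G)=\frac1{4\pi}\int_{\R^3}\int_{\Sp}|v-v_*|F(v_*')G(v')\dd\sigma\dd v_*,\qquad \nu[F]=\int_{\R^3}|v-v_*|F(v_*)\dd v_*,
\]
and $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$. We use three assumptions on the well.
\begin{itemize}
\item[(A1)] The origin belongs to $\Omega$ and is the only critical point of $\phi$ in $\overline\Omega$. Moreover, $\phi(0)=0$ and $\nabla^2\phi(0)=\operatorname{diag}(\omega_1^2,\omega_2^2,\omega_3^2)$ with $\omega_i>0$.
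\item[(A2)] No solution of $\ddot X=-\nabla\phi(X)$ stays on $\partial\Omega$ for all time.
\item[(A3)] The Taylor series at the origin of the following twelve functions are linearly independent:
\begin{equation}\label{e:twelve}
1,\quad |x|^2,\quad 2\phi+x\cdot\nabla\phi,\quad (x\times\nabla\phi)_i,\quad x_i,\quad \partial_i\phi\qquad(i=1,2,3).
\end{equation}
\end{itemize}
For example, all three hold for $\phi=\sum_i(\frac12\omega_i^2x_i^2+\delta x_i^4)$ when the $\omega_i$ are distinct and $\delta>0$ is small (see Remark \ref{r:example}).

Let $H(x,v)=|v|^2/2+\phi(x)$. The Maxwellian with mass $N$ and temperature $1/\beta$ is
\[ M_{N,\beta}=\frac{Ne^{-\beta H}}{\iint_{\cO}e^{-\beta H}\dd x\dd v}. \]
It solves the first line of \eqref{e:boltzmann} but violates the boundary condition. The mass and the energy of a solution,
\[ N(t)=\iint_{\cO}F\dd x\dd v,\qquad E(t)=\iint_{\cO}HF\dd x\dd v, \]
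both decrease. A particle that leaves has energy at least $D$, so in a cold gas it takes away much more than its share of the energy. Collisions should then bring the remaining particles to equilibrium at a lower temperature. This process is called evaporative cooling.

Our first theorem shows that \eqref{e:boltzmann} follows this scenario for all time, and determines its speed. Mild solutions are defined in Section \ref{s:mild}.

\begin{thm}\label{t:main}
Assume \textup{(A1)--(A3)} and let $N_0>0$. There are constants $\beta_*$ and $C$, depending on $\phi$, $D$ and $N_0$, with the following property. Let $\beta_0\ge\beta_*$, let $M_0=M_{N_0,\beta_0}$, and let $F_0\geq 0$ be a Borel function such that
\begin{equation}\label{e:data}
|F_0-M_0|\le 2e^{-\beta_0(D-H)/2}M_0\quad\text{in }\cO.
\end{equation}
Then \eqref{e:boltzmann} has a unique global mild solution $F$ with initial data $F_0$.

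Let $M(t)=M_{N(t),\beta(t)}$ be the Maxwellian with the same mass and energy as $F(t)$. For all sufficiently large $t$,
\begin{gather}
\tfrac12\log\log t-C\le D\beta(t)-\log t\le 4\log\log t+C,\label{e:law}\\
|F(t)-M(t)|\le t^{-1/2}(\log t)^Ce^{-H}\quad\text{in }\cO.\label{e:close}
\end{gather}
The mass decreases to a limit $N_\infty\ge(1-C/\beta_0)N_0>0$, and $N(t)-N_\infty\sim 3N_\infty/\log t$ as $t\to\infty$.
\end{thm}

Condition \eqref{e:data} holds for the truncated Maxwellian $M_0\one_{H<D}$. More generally, it holds whenever $0\le F_0\le 2M_0$ and $F_0=M_0$ on $\{H\le D-1/\beta_0\}$. In particular, it allows data in $C_c^\infty(\cO)$.

A harmonic well does not satisfy (A3), because the gas can oscillate in it as a rigid body. A symmetry of the data removes these oscillations.

\begin{thm}\label{t:main2}
Let $\phi=\frac12\sum_i\omega_i^2x_i^2$ with $0<\omega_1<\omega_2<\omega_3$, and let $D>0$. The conclusions of Theorem \ref{t:main} hold for the data that satisfy, in addition, $F_0(-x,-v)=F_0(x,v)$.
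\end{thm}

In both cases, the solution becomes singular in infinite time.

\begin{cor}\label{c:dirac}
The solutions of Theorems \ref{t:main} and \ref{t:main2} converge weakly to the measure $N_\infty\delta_{(0,0)}$ as $t\to\infty$, and
\[
\sup_{x,v}F\sim N_\infty\omega_1\omega_2\omega_3\Big(\frac{\log t}{2\pi D}\Big)^3,\qquad
\sup_x\int_{\R^3}F\dd v\sim N_\infty\omega_1\omega_2\omega_3\Big(\frac{\log t}{2\pi D}\Big)^{3/2}.
\]
\end{cor}

Evaporative cooling of trapped atoms was proposed by Hess \cite{Hess}. It is the method by which dilute gases were first brought to Bose--Einstein condensation; see \cite{KvD}. The standard kinetic theory of its classical stage is due to Luiten, Reynolds and Walraven \cite{LRW}. That theory assumes that $F$ depends on $(x,v)$ only through $H$ and that every particle with $H>D$ is removed. It then approximates $F$ by a truncated Maxwellian. The resulting loss rate is $e^{-\beta D}$ up to powers of $\beta$, which predicts the leading term of \eqref{e:law}. To our knowledge, this picture had not been derived from the inhomogeneous Boltzmann equation. We also know of no earlier example of bounded initial data for which the elastic, classical Boltzmann equation with a smooth, time-independent force produces a Dirac mass.

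The closest rigorous results concern the stability of a fixed state. Guo \cite{Guo} treats bounded domains with incoming data near a Maxwellian, and Kim \cite{Kim} treats a large potential on the torus. For confining potentials in the whole space, \cite{DuanLi,CDHMMS} prove convergence for linear equations whose collision operator does not depend on $x$. In the true linearization, the collision frequency carries the factor $e^{-\beta\phi}$. This degeneracy is handled by He, Ji and Li \cite{HJL} for the linearized Boltzmann equation in radial wells, and by Cao, He and Ji \cite{CHJ} for the nonlinear Landau equation in a harmonic well. All of these solutions approach a bounded stationary or periodic state, whereas the solutions here have no such state to approach. In a different direction, finite-time singularities were recently constructed for very hard potentials \cite{BCGJVY,JSWZZ}, and for homoenergetic solutions of the Landau equation, which have infinite mass \cite{CGN}.

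Our approach comes from Silvestre and Snelson \cite{SS}. For the non-cutoff equation on the torus, they obtain global solutions near a Maxwellian from short-time existence and two conditional theorems, one on regularity and one on the trend to equilibrium \cite{DV}. Their observation is that the hypotheses of these theorems hold up to the first time the solution leaves a neighborhood of the Maxwellian, and that the conclusions then prevent it from leaving. We apply this idea to a shrinking neighborhood of the moving Maxwellian $M(t)$. The three ingredients take the following form.
\begin{enumerate}
\item \textbf{Short-time existence} (Proposition \ref{p:short}). A solution can be continued while a weighted $L^\infty$ norm stays bounded.
\item \textbf{A conditional upper bound} (Proposition \ref{p:upper}). As long as $F-M$ lies below a certain barrier and is small in $L^2$, it lies below half of that barrier.
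\item \textbf{A conditional trend to equilibrium} (Proposition \ref{p:trend}). Under the same conditions, the $L^2$ norm cannot reach its threshold.
\end{enumerate}
Unlike in \cite{SS}, the conditional results are not available in the literature, since we need them as $\beta\to\infty$. Their proofs occupy most of the paper.

\subsection{Strategy for the proof}

At temperature $1/\beta$, the gas fills a region of size $\beta^{-1/2}$, in which the collision frequency is of order $\beta$. Three time scales are involved. This dense core relaxes in a time that is polynomial in $\beta$. A particle outside the core collides or escapes within a time $e^{\kappa\beta D}$, where $\kappa<1$ thanks to (A2). Finally, the temperature changes on the time scale $e^{\beta D}$.

The gaps between these scales are exponential, so we can afford to lose any fixed power of $\beta$. For the upper bound, we iterate Duhamel's formula twice, as in \cite{Vidav,Guo}; see \cite{GJJ} for a version with a large collision frequency and \cite{Kim} for a version with a potential. For the trend to equilibrium, we note that very little is dissipated just before the $L^2$ norm first reaches its threshold. In the core, the perturbation is then almost a combination of collision invariants, and almost solves the transport equation. Boltzmann's classification of such functions (see \cite{CDHMMS}) leaves only a change of mass or temperature, thanks to (A3). Both are excluded by the choice of $M(t)$. Asymmetry conditions like (A3) are used for the same purpose in \cite{DuanLi}.

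It remains to show that particles do escape at the expected rate. We follow those that are created by collisions at the edge of the core, near a trajectory that joins the bottom of the well to the rim.

\subsection{Further results and limitations}

The growth in Corollary \ref{c:dirac} does not depend on our choice of data. The next statement is only qualitative, but it has no smallness assumption.

\begin{prop}\label{p:general}
Assume \textup{(A1)}. If $F$ is any global mild solution of \eqref{e:boltzmann} with $E(0)<DN(0)$, then $\sup_{t,x,v}\vv^5F=\infty$.
\end{prop}

We do not prove global existence or \eqref{e:law} for such general data. The neighborhood \eqref{e:data} is exponentially small at the bottom of the well. We also do not treat radial wells, for which both (A2) and (A3) fail, and we make no claim about derivatives of $F$.

\subsection{Notation}

We write $\vv=(1+|v|^2)^{1/2}$, $z=(x,v)$, $u=\sqrt\beta\,v$ and $\cT=v\cdot\nabla_x-\nabla\phi\cdot\nabla_v$. The flow of $\cT$ is $Z_\tau(z)=(X_\tau,V_\tau)$. It preserves $H$ and the Lebesgue measure. The constants $c$, $C$, and those implicit in $\lesssim$ and $\approx$, may depend on $\phi$, $D$ and $N_0$, but not on $\beta$. Unless another limit is indicated, $o(1)$ denotes a quantity that tends to zero as $\beta\to\infty$, uniformly in $(t,z)$ and in the solution.

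\section{Preliminaries}

\subsection{Mild solutions}\label{s:mild}

Let $w_b=(1+H)^{-2}e^{-bH}$ and $w=w_1$. For $z\in\cO$, let $\tau_{\rm in}(z)=\inf\{\tau>0:X_{-\tau}\notin\Omega\}$. A \emph{mild solution} on $[0,T]$ is a Borel function $F\ge 0$ such that $F/w$ is bounded and, for all $(t,z)\in[0,T]\times\cO$,
\[
F(t,z)=\one_{t<\tau_{\rm in}}F_0(Z_{-t})+\int_0^{\min(t,\tau_{\rm in})}Q(F,F)(t-\tau,Z_{-\tau})\dd\tau .
\]
A global mild solution is a mild solution on $[0,T]$ for every $T$.

Such a function is Lipschitz along trajectories, so it has a trace on $\Sigma_+=\{x\in\partial\Omega,\ v\cdot n>0\}$. Collisions conserve mass and energy. Hence Green's formula for $\partial_t+\cT$ shows that $N$ and $E$ are locally Lipschitz, with
\begin{equation}\label{e:flux}
-N'=J_0:=\int_{\Sigma_+}F\,v\cdot n\dd S\dd v,\qquad -E'=J_1:=\int_{\Sigma_+}HF\,v\cdot n\dd S\dd v\ \ge DJ_0 .
\end{equation}
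In particular,
\begin{equation}\label{e:mass}
N(t)\ge N(0)-E(0)/D .
\end{equation}

\subsection{The temperature}

By (A1), we have $\phi\approx|x|^2$ in $\Omega$. Let $\bar E(\beta)$ be the energy of $M_{1,\beta}$. Then $-\bar E'(\beta)$ is the variance of $H$, and Laplace's method gives, as $\beta\to\infty$,
\begin{equation}\label{e:laplace}
\iint_{\cO}e^{-\beta H}\dd x\dd v\sim\frac{(2\pi/\beta)^3}{\omega_1\omega_2\omega_3},\qquad \bar E(\beta)\sim\frac3\beta,\qquad \bar E'(\beta)\sim-\frac3{\beta^2}.
\end{equation}
Consider a mild solution whose data satisfies \eqref{e:data} with $\beta_0$ large, and define $\beta(t)$ by $\bar E(\beta(t))=E(t)/N(t)$. Integrating \eqref{e:data} against $1$ and $H$, we find
\begin{equation}\label{e:beta0}
|N(0)/N_0-1|+|\beta(0)/\beta_0-1|\lesssim e^{-\beta_0D/2}.
\end{equation}
Thus \eqref{e:mass} gives $N(t)\ge(1-C/\beta_0)N_0$. Moreover, $(E/N)'=-(J_1-\bar E J_0)/N$, and $\bar EJ_0\le J_1/2$ as long as $\bar E\le D/2$. It follows that $\beta(t)$ is nondecreasing, and that
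\begin{equation}\label{e:betaprime}
\beta'\approx\beta^2J_1,\qquad M(t)\approx\beta^3e^{-\beta H},\qquad |\partial_tM|\lesssim\beta^2J_1(1+H)M .
\end{equation}
The last bound comes from $\partial_t\log M=N'/N-\beta'(H-\bar E)$. Since $\beta(t)\geq\beta(0)$, any quantity that is $o(1)$ can be made small for all times by taking $\beta_*$ large.

\subsection{Trajectories}

The force is bounded in $\Omega$. So there is an $E_*$ such that a trajectory with $H>E_*$ leaves $\overline\Omega$ within a time $CH^{-1/2}<1$. Consequently,
\begin{equation}\label{e:length}
\int_0^\tau\langle V_s\rangle\dd s\lesssim1+\tau\qquad\text{if }X_s\in\overline\Omega\text{ for all }s\in[0,\tau].
\end{equation}
The next lemma says that the particles that stay in $\Omega$ regularly visit a denser region.

\begin{lemma}\label{l:visit}
There are $\kappa\in(0,1)$, $\tau_0\ge1$ and $c>0$ with the following property. A trajectory that stays in $\overline\Omega$ during an interval of length $\tau_0$ spends a time at least $c$ of that interval in $\{\phi\le\kappa\min(H,D)\}$.
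\end{lemma}

\begin{proof}
Otherwise, there are trajectories $X^j:[-j,j]\to\overline\Omega$, with energies $0<H_j\le E_*$, that spend a time less than $1/j$ in $\{\phi\le(1-1/j)\min(H_j,D)\}$. We may assume that $H_j\to H_\infty$.

If $H_\infty>0$, a subsequence converges to a trajectory in $\overline\Omega$ on which $\phi\ge\min(H_\infty,D)$ at all times. For $H_\infty\le D$, this trajectory is at rest away from the origin, contradicting (A1). For $H_\infty>D$, it contradicts (A2).

If $H_\infty=0$, a subsequence of $X^j/\sqrt{H_j}$ converges to a solution of $\ddot X=-\nabla^2\phi(0)X$ with total energy one and kinetic energy identically zero. This is impossible.
\end{proof}

We also need a path along which particles can escape. The following fact is classical in mechanics (see \cite{Kozlov}).

\begin{lemma}\label{l:brake}
There are $x_*\in\partial\Omega$ and $\tau_*>0$ such that the trajectory through $(x_*,0)$ satisfies $X_{-\tau}\in\Omega$ for $0<\tau\le\tau_*$, and $X_{-\tau_*}=0$.
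\end{lemma}

\begin{proof}
For $\delta\in(0,1)$, take a shortest path from $0$ to $\partial\Omega$ in the Riemannian metric $2(D+\delta-\phi)|\mathrm dx|^2$. It is a geodesic, so by Maupertuis' principle it is a trajectory of energy $D+\delta$. Its length $\int|V|^2\dd\tau$ is bounded independently of $\delta$. By (A1) and compactness, $\int|V|^2\dd\tau\ge c$ on every unit time interval of a trajectory in $\overline\Omega$ with energy in $[D,D+1]$. Hence the duration of the path is bounded too.

Letting $\delta\to0$, we obtain a trajectory of energy $D$ that starts at the origin and reaches $\partial\Omega$. We stop it at its first arrival, where its velocity must vanish.
\end{proof}

\subsection{Carleman representation and pointwise estimates}

The operator $Q^+$ is symmetric in its two arguments. In polar coordinates, Carleman's representation \cite{Carleman} reads
\begin{equation}\label{e:carleman}
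Q^+(F,G)(v)=c\int_{\Sp}\Big(\int_{y\perp\sigma}F(v+y)\dd y\Big)\Big(\int_0^\infty rG(v-r\sigma)\dd r\Big)\dd\sigma .
\end{equation}
For $M=M_{N,\beta}$ with $N\approx N_0$ and $\beta$ large, we define
\[
\nu=\nu[M],\qquad Kh=2Q^+(M,h)-M\nu[h],\qquad \cK h=2Q^+(M,h)+M\nu[h].
\]
Then $Q(M+h,M+h)=Kh-\nu h+Q(h,h)$ and $|Kh|\le\cK|h|$. In the variable $u=\sqrt\beta\,v$, each of $\nu$, $K$ and $\cK$ is a fixed operator multiplied by a factor comparable to $\beta e^{-\beta\phi}$. In particular,
\begin{equation}\label{e:nu}
\nu\approx\beta e^{-\beta\phi}\uu .
\end{equation}
By \eqref{e:carleman}, the fixed operator corresponding to $\cK$ has a kernel $0\le k(u,u')\lesssim|u-u'|^{-1}+|u-u'|$.

Estimates of the following type are standard. We include the proof to record the dependence on $\beta$.

\begin{lemma}\label{l:gain}
The following hold in $\cO$.
\begin{enumerate}
\item[(a)] $Q^+(w_b,w_b)\lesssim w_b$ for $b\in\{\frac12,1\}$.
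\item[(b)] $\cK e^{-\theta\beta H}\lesssim\uu^{-2}\nu e^{-\theta\beta H}\lesssim\beta e^{-\theta\beta H}$ for $\theta\in\{\frac12,\frac34\}$.
\item[(c)] $\cK w\lesssim\beta^2\nu w$ everywhere, and $\cK w\lesssim|v|^{-2}\nu w$ for $|v|\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $v=s\sigma+v_\perp$ with $v_\perp\perp\sigma$. The plane in \eqref{e:carleman} is at distance $|s|$ from the origin, and $|v-r\sigma|^2=|v_\perp|^2+(r-s)^2$.

Since $w_b\approx\vv^{-4}e^{-b|v|^2/2}$, we get
\[ Q^+(w_b,w_b)\lesssim e^{-b|v|^2/2}\int_{\Sp}\langle s\rangle^{-3}\langle v_\perp\rangle^{-4}\dd\sigma\lesssim\vv^{-5}e^{-b|v|^2/2}. \]
In the last step we treat the regions $|s|\le|v_\perp|$ and $|s|>|v_\perp|$ separately. This proves (a).

For (b), we use the variable $u$ and put $s=u\cdot\sigma$. Then
\[
\frac{Q^+(M,e^{-\theta\beta H})}{e^{-\theta\beta H}}\approx\beta e^{-\beta\phi}\int_{\Sp}\int_0^\infty re^{-(1-\theta)s^2/2-\theta(r-s)^2/2}\dd r\dd\sigma\lesssim\beta e^{-\beta\phi}\uu^{-1}.
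\]
The corresponding ratio for $M\nu[e^{-\theta\beta H}]$ is at most $C\beta e^{-\beta\phi}\uu e^{-(1-\theta)|u|^2/2}$.

For (c), we return to $s=v\cdot\sigma$ and use $w(v-r\sigma)\lesssim\langle s\rangle^4e^{s^2/2-(r-s)^2/2}w(v)$. This gives
\[
Q^+(M,w)\lesssim\beta^2e^{-\beta\phi}w\int_{\Sp}\langle s\rangle^5e^{-(\beta-1)s^2/2}\dd\sigma\lesssim\beta\uu^{-2}\nu w .
\]
Finally, $M\nu[w]\lesssim\beta^2e^{-|u|^2/4}\nu w$.
\end{proof}

\subsection{Coercivity}

Let $Lg=e^{\beta H/2}(\nu-K)(e^{-\beta H/2}g)$. Let $\Pi$ be the orthogonal projection in $L^2(\R^3_v)$ onto the span of $e^{-\beta|v|^2/4}\{1,v_1,v_2,v_3,|v|^2\}$, and write $g^\perp=g-\Pi g$. The linearized hard sphere operator is symmetric, vanishes on the range of $\Pi$, and has a spectral gap \cite[Chapter 7]{CIP}. After scaling, the gap takes the form
\begin{equation}\label{e:gap}
\int_{\R^3}g\,Lg\dd v\ge c\beta e^{-\beta\phi}\int_{\R^3}|g^\perp|^2\dd v .
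\end{equation}

\section{Short-time existence and conditional estimates}

\subsection{Short-time existence}

\begin{prop}\label{p:short}
If $0\le F_0\le Aw$, then \eqref{e:boltzmann} has a mild solution on $[0,T]$, where $T>0$ depends only on $A$ and the well. Mild solutions are unique.
\end{prop}

\begin{proof}
We use the usual positivity-preserving iteration. Set $F^0=0$, and solve
\[ (\partial_t+\cT+\nu[F^j])F^{j+1}=Q^+(F^j,F^j) \]
along trajectories, with initial data $F_0$ and zero incoming data. The weights $w_b$ are constant along trajectories, so Lemma \ref{l:gain}(a) gives $0\le F^j\le2Aw$ for $t\le c/A$. The differences $d^j=F^{j+1}-F^j$ satisfy
\[ (\partial_t+\cT+\nu[F^j])d^j=Q^+(F^j+F^{j-1},d^{j-1})-\nu[d^{j-1}]F^j . \]
Since $\vv w\lesssim w_{1/2}$, the right side is bounded by $CAw_{1/2}\sup|d^{j-1}/w_{1/2}|$. For small $T$, the sequence $F^j/w_{1/2}$ therefore converges uniformly, and the limit of $F^j$ is a mild solution. The same estimate, applied to the difference of two solutions, gives uniqueness.
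\end{proof}

\subsection{The barrier}

Let $p\ge6$ be a constant, to be chosen in Proposition \ref{p:trend}. The threshold $\beta_*$ is chosen after $p$. We define
\begin{equation}\label{e:barrier}
\eps=e^{-\beta D/2},\qquad W=W_1+W_2+W_3:=\beta^{p+5}\eps e^{-3\beta H/4}+\beta^4\eps e^{-\beta H/2}+e^{-\beta^2}w .
\end{equation}
The term $W_1$ bounds the perturbation in the core, and $W_2$ bounds the effect of the boundary condition. The term $W_3$ fixes the decay at very large velocities, so that we do not have to improve it as $\beta$ grows. We also use the local averages
\[ [h]_R(x)=\beta^{3/2}\int_{|v|\le R/\sqrt\beta}|h(x,v)|\dd v . \]

\begin{lemma}\label{l:barrier}
Let $\beta$ be large and $|h|\le W$.
\begin{enumerate}
\item[(a)] On $\{H\ge D\}$, $W_1+M=o(1)W_2$. On $\{H\le\beta/2\}$, $\beta^2W_3=o(1)W_2$. Also, $|\partial_\beta W|\lesssim\beta W$.
\item[(b)] $|Q(h,h)|\lesssim\beta^{p+5}\eps e^{-\beta\phi/2}\vv W$.
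\item[(c)] For each $\eta>0$ there is an $R$ such that, for $\beta$ large,
\[ |Kh|\le\eta\nu W+C_R\,\beta e^{-\beta H}\one_{|u|\le R}[h]_R . \]
\item[(d)] If $|u|\le R$, then $[h]_R(x)\le C_RW(x,0)$ and $W(x,0)\le C_RW(x,v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (d) and the first two claims in (a) follow directly from \eqref{e:barrier}. For $i=1,2$, we have $|\partial_\beta W_i|\lesssim(1+H)W_i$. This is at most $C\beta W_i$ when $H\le4\beta$, and at most $W_3$ when $H\geq4\beta$. Since $\partial_\beta W_3=-2\beta W_3$, part (a) follows.

For (b), let $m=\beta^{p+5}\eps e^{-\beta\phi/2}$. We have $W\lesssim mw$. This bounds $\nu[W]W$ and, by Lemma \ref{l:gain}(a), also $Q^+(W,W_3)$. For $1\le i\le j\le2$, conservation of energy gives $W_i(v_*')W_j(v')\le me^{-\beta|v_*|^2/4}W_j(v)$. This bounds the remaining terms.

For (c), Lemma \ref{l:gain}(c) and part (a) give $\cK W_3=o(1)\nu W$. By Lemma \ref{l:gain}(b), there is an $R_0$ such that $\cK(W_1+W_2)\le\frac\eta2\nu W$ for $|u|>R_0$. For $|u|\le R_0$, consider the part of the kernel $k$ where $|u'|>R$ or $|u-u'|<1/R$. Applied to $W_1+W_2$, it contributes at most $\frac\eta2\nu W$ if $R\ge R_0$ is large. The rest of the kernel is bounded by $C_R$, and $e^{-\beta\phi}\le C_Re^{-\beta H}$ on its support.
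\end{proof}

For the remainder of this section, $F$ is a mild solution on $[0,T]$ with data satisfying \eqref{e:data}. We evaluate $\eps$ and $W$ at $\beta=\beta(t)$, and set
\[ f=F-M(t),\qquad \cN(t)=\big\|\one_{H<D}\,e^{\beta(t)H/2}f(t)\big\|_{L^2(\cO)} . \]
The function $f$ equals $-M$ on the incoming boundary, and it solves
\begin{equation}\label{e:f}
(\partial_t+\cT+\nu)f=Kf+Q(f,f)-\partial_tM .
\end{equation}
By \eqref{e:data} and \eqref{e:beta0}, we have $|f(0)|\lesssim\beta^3\eps e^{-\beta_0H/2}$. This is at most $C\beta^{-1}W_2$ for $H\le4\beta$, and it is $o(1)W_3$ for $H\ge4\beta$. Therefore
\begin{equation}\label{e:initial}
|f(0)|=o(1)W(0),\qquad \cN(0)\lesssim\beta^3\eps .
\end{equation}

Both conditional estimates start from the hypothesis
\begin{equation}\label{e:conditional}
|f(t)|\le W(t)\quad\text{and}\quad\cN(t)\le\beta(t)^p\eps(t)\qquad\text{for all }t\in[0,T].
\end{equation}
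Its first consequence is that the Maxwellian moves slowly.

\begin{lemma}\label{l:slow}
Assume \eqref{e:conditional}. Then
\begin{equation}\label{e:slow}
J_1\lesssim\beta^2\eps^2,\qquad \beta'\lesssim\beta^4\eps^2,\qquad|\partial_tM|\lesssim\beta^7(1+H)e^{-\beta(H+D)} .
\end{equation}
Let $\beta=\beta(t)$ and $\Lambda=e^{(1+\kappa)\beta D/2}$. For $s\in[0,T]$ with $|s-t|\le\Lambda$, we have $|\beta(s)-\beta|\lesssim\beta^4\eps^2|s-t|$. Moreover, $W(s)=(1+o(1))W(t)$ and $\nu(s)\approx\nu(t)$.
\end{lemma}

\begin{proof}
On $\Sigma_+$ we have $H\ge D$, so Lemma \ref{l:barrier}(a) gives
\begin{equation}\label{e:trace}
F\le2\beta^4\eps^2e^{-\beta|v|^2/4}+e^{-\beta^2}w\qquad\text{on }\Sigma_+ .
\end{equation}
This proves the bound on $J_1$, and \eqref{e:betaprime} gives the rest of \eqref{e:slow}. In particular, $\beta^{-4}e^{\beta D}$ is a Lipschitz function of time with a uniform constant. Its value at time $t$ is exponentially larger than $\Lambda$, which gives the bound on $\beta(s)-\beta$. This difference is exponentially small, so the last two claims follow from Lemma \ref{l:barrier}(a) and \eqref{e:nu}.
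\end{proof}

\subsection{Uniform upper bounds}

We first show that only recent collisions between slow particles in the core contribute significantly to $f$.

\begin{lemma}\label{l:duhamel}
For each $\eta>0$ there is an $R$ such that the following holds if $\beta_*$ is large. Assume \eqref{e:conditional}. Let $(t,z)\in[0,T]\times\cO$, $\beta=\beta(t)$ and $\lambda=\beta e^{-\beta H(z)}$. Then
\[
|f(t,z)|\le\eta W(t,z)+C_R\one_{\beta H\le2\log\beta}\int_0^{\min(t,\tau_0)}\lambda e^{-c\lambda\tau}\,\one_{\sqrt\beta|V_{-\tau}|\le R}\,[f]_R(t-\tau,X_{-\tau})\dd\tau .
\]
\end{lemma}

\begin{proof}
We integrate \eqref{e:f} backward along the trajectory for a time $\bar\tau=\min(t,\tau_{\rm in},\Lambda)$. By Lemma \ref{l:slow}, the barrier is constant along this arc up to a factor $1+o(1)$. Replacing $\beta(t-\tau)$ with $\beta$ in Lemma \ref{l:barrier}(c) only requires a slightly larger $R$. Let
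\[ P(\tau)=\exp\Big(-\int_0^\tau\nu(t-s,Z_{-s})\dd s\Big). \]
Then $\int_0^{\bar\tau}\nu P\dd\tau\le1$. By \eqref{e:nu} and Lemma \ref{l:visit},
\begin{equation}\label{e:survival}
P(\tau)\le e^{-c\lambda\tau}\ \text{ for }\tau\le\bar\tau,\qquad P(\tau)\le\exp\big(-c\tau\beta e^{-\kappa\beta\min(H,D)}\big)\ \text{ for }\tau_0\le\tau\le\bar\tau .
\end{equation}

The endpoint term $P(\bar\tau)f(t-\bar\tau,Z_{-\bar\tau})$ is $o(1)W$. If $\bar\tau=\tau_{\rm in}$, this follows from Lemma \ref{l:barrier}(a), because $H\ge D$. If $\bar\tau=t$, it follows from \eqref{e:initial}. If $\bar\tau=\Lambda$, it follows from \eqref{e:survival}.

Next, \eqref{e:survival} gives $\int_0^{\bar\tau}P\dd\tau\lesssim e^{\kappa\beta(H+D)/2}$. By \eqref{e:slow}, the contribution of $\partial_tM$ is at most
\[ C\beta^3(1+H)e^{-(1-\kappa)\beta(H+D)/2}\,W_2=o(1)W . \]

For the quadratic term, we use $\vv e^{-\beta\phi}\lesssim\nu$, the Cauchy--Schwarz inequality and \eqref{e:length}:
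\[
\int_0^{\bar\tau}P\,\langle V_{-\tau}\rangle e^{-\beta\phi(X_{-\tau})/2}\dd\tau\lesssim\Big(\int_0^{\bar\tau}\nu P\dd\tau\Big)^{1/2}\Big(\int_0^{\bar\tau}\langle V_{-\tau}\rangle\dd\tau\Big)^{1/2}\lesssim\Lambda^{1/2}.
\]
Since $\eps\Lambda^{1/2}=e^{-(1-\kappa)\beta D/4}$, Lemma \ref{l:barrier}(b) shows that $Q(f,f)$ contributes $o(1)W$.

Finally, we apply Lemma \ref{l:barrier}(c) to $Kf$, with $\eta/4$ in place of $\eta$. Its first term contributes at most $\eta W/2$. Its second term is bounded by $C_R\lambda W$, by Lemma \ref{l:barrier}(d). The times $\tau\ge\tau_0$ contribute $o(1)W$, because
\[
\int_{\tau_0}^\infty\lambda\exp(-c\tau\beta e^{-\kappa\beta H})\dd\tau\lesssim e^{-(1-\kappa)\beta H}\exp(-c\beta e^{-\kappa\beta H})\lesssim\beta^{-(1-\kappa)/\kappa}.
\]
If $\beta H>2\log\beta$, then $\lambda\le1/\beta$, and the times $\tau\le\tau_0$ also contribute $o(1)W$. What remains is the integral in the statement.
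\end{proof}

\begin{prop}\label{p:upper}
If $\beta_*$ is large and \eqref{e:conditional} holds, then $|f|\le W/2$ on $[0,T]\times\cO$.
\end{prop}

\begin{proof}
Apply Lemma \ref{l:duhamel} at $(t,z)$ with $\eta=1/4$, which fixes $R$. We may assume that $\beta H(z)\le2\log\beta$. We must estimate $[f]_R(s,y)$, where $s=t-\tau$, $y=X_{-\tau}(z)$ and $\sqrt\beta|V_{-\tau}(z)|\le R$. At such a point, $W(s,y,0)\le C_RW(t,z)$.

Let $B$ be the ball $\{|v'|\le R/\sqrt\beta\}$. For each $v'\in B$, apply Lemma \ref{l:duhamel} again at $(s,y,v')$, with a smaller constant $\eta'$ and the corresponding radius $R'$. The new value of $\lambda$ is comparable to $\lambda_0=\beta e^{-\beta\phi(y)}\le\beta$, with constants depending on $R$. Averaging over $B$, we get
\begin{equation}\label{e:second}
[f]_R(s,y)\le C_R\eta'W(t,z)+C_{R,R'}\int_0^{\min(s,\tau_0)}\lambda_0e^{-c_R\lambda_0\tau'}G(\tau')\dd\tau',
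\end{equation}
where, with $(X',V')=Z_{-\tau'}(y,v')$,
\[ G(\tau')=\beta^{3/2}\int_B\one_{\sqrt\beta|V'|\le R'}\,[f]_{R'}(s-\tau',X')\dd v' . \]

Let $\delta>0$ be small. Call $\tau'$ exceptional if $\tau'\le\delta/\beta$, or if $\tau'$ is within $\delta$ of a positive multiple of some $\pi/\omega_i$. The weight $\lambda_0e^{-c_R\lambda_0\tau'}$ is at most $\min(\beta,C_R/\tau')$, so its integral over the exceptional times is at most $C_R\delta$. By Lemma \ref{l:barrier}(d), $G\le C_{R,R'}W(t,z)$. Hence these times contribute at most $C_{R,R'}\delta W(t,z)$ to \eqref{e:second}.

For the other times we change variables. The trajectories involved have energy $O(\log\beta/\beta)$, so $\nabla^2\phi=\nabla^2\phi(0)+o(1)$ along them. The linearized equations of motion give
\[ \frac{\partial X'}{\partial v'}=-\operatorname{diag}\Big(\frac{\sin\omega_i\tau'}{\omega_i}\Big)+o(1)\tau'\qquad\text{for }\tau'\le\tau_0,\ v'\in B. \]
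If $\tau'$ is not exceptional, then $|\sin\omega_i\tau'|\ge c_\delta\tau'$. For $\beta$ large, the map $v'\mapsto X'$ is then injective on the convex set $B$, and its Jacobian is at least $c_\delta\beta^{-3}$ in absolute value. All the points at which $G$ evaluates $f$ lie in $\{H<D\}$. The Cauchy--Schwarz inequality gives
\[
G(\tau')\le C_{R,R'}\beta^{3/2}\Big(\int_B\int_{|v''|\le R'/\sqrt\beta}|f(s-\tau',X',v'')|^2\dd v''\dd v'\Big)^{1/2}\le C_{R,R',\delta}\,\beta^3\cN(s-\tau').
\]
By \eqref{e:conditional}, this is at most $C_{R,R',\delta}\beta^{p+3}\eps$. On the other hand, $W_1(t,z)\ge\beta^{p+7/2}\eps$, because $\beta H(z)\le2\log\beta$.

Inserting these bounds in the first application of Lemma \ref{l:duhamel}, we arrive at
\[ |f(t,z)|\le\Big(\frac14+C_R\eta'+C_{R,R'}\delta+C_{R,R',\delta}\,\beta^{-1/2}\Big)W(t,z). \]
We choose $\eta'$, then $\delta$, and then $\beta_*$.
\end{proof}

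\subsection{Trend to equilibrium}

The next lemma is a quantitative version of the classification of local Maxwellian solutions. In it, $\beta$ and $M$ do not depend on time. Let $B_r$ denote the cube $(-r,r)^3$. We take $r=(C_*\log\beta/\beta)^{1/2}$, where $C_*$ is fixed so that
\begin{equation}\label{e:r}
\beta\phi\ge24\log\beta\quad\text{in }\Omega\setminus B_r .
\end{equation}
For $\beta$ large, $B_{3r}\subset\Omega$ and $e^{\beta\phi}\le\beta^C$ in $B_{3r}$. We set $\cC=(0,3)\times B_{3r}$ and $\cC'=(1,2)\times B_r$.

\begin{lemma}\label{l:rigidity}
There is a constant $C_1$ such that the following holds for $\beta$ large. Let $0<\Delta\le a$, and let $g$ solve $(\partial_t+\cT+L)g=S$ in $\cC\times\R^3$ in the sense of distributions, with
\[ \|g\|_{L^2(\cC\times\R^3)}\le 2a,\qquad\|g^\perp\|_{L^2(\cC\times\R^3)}+\|S\|_{L^\infty(\cC\times\R^3)}\le\Delta . \]
Then there are constants $\bar\alpha,\bar\gamma$ such that
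\[ \|g-(\bar\alpha+\bar\gamma H)e^{-\beta H/2}\|_{L^2(\cC'\times\R^3)}\le\beta^{-1}a+\beta^{C_1}\Delta . \]
\end{lemma}

\begin{proof}
Write $\Pi g=e^{-\beta H/2}q$, where $q=\alpha+b\cdot v+\gamma H$. The coefficients $U=(\alpha,b,\gamma)$ depend on $(t,x)$, and $\|U\|_{L^2(\cC)}\le\beta^Ca$. We have
\[ e^{-\beta H/2}(\partial_t+\cT)q=S-(\partial_t+\cT+L)g^\perp , \]
and
\begin{equation}\label{e:cubic}
(\partial_t+\cT)q=(\partial_t\gamma+v\cdot\nabla\gamma)H+\nabla b:v\otimes v+v\cdot(\partial_tb+\nabla\alpha)+\partial_t\alpha-b\cdot\nabla\phi .
\end{equation}
Integrate the first identity in $v$ against $e^{-\beta|v|^2/4}$ times the monomials of degree at most three, moving $L$ and $\nabla_v$ onto these functions. Inverting their Gram matrix, and multiplying by $e^{\beta\phi/2}$, costs a power of $\beta$. Thus every coefficient of the polynomial \eqref{e:cubic} in $v$ has the form
\begin{equation}\label{e:Hminus}
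h_0+\operatorname{div}_{t,x}h_1,\qquad\|h_0\|_{L^2(\cC)}+\|h_1\|_{L^2(\cC)}\le\beta^C\Delta .
\end{equation}

\medskip\noindent\textbf{Step 1: $U$ is almost constant in a weak sense.}
Call a distribution $Y$ on $\cC$ negligible, and write $Y\equiv0$, if $|\langle Y,\psi\rangle|\le\beta^C\Delta\|\psi\|_{C^k}$ for all $\psi\in C_c^\infty(\cC)$. The constants $C$ and $k$ will increase finitely many times. Derivatives of negligible distributions are negligible, and so are their products with fixed smooth functions.

Let $\zeta(x)=r^{-3}\prod_i\zeta_1(x_i/r)$, where $\zeta_1\in C_c^\infty(-1,1)$ is even, nonnegative and has integral one. Given a test function $\psi$, we integrate in one variable at a time to write $\psi-\zeta\int\psi\dd x=\operatorname{div}_x\Psi$, with $\Psi\in C_c^\infty(\cC)$ and $\|\Psi\|_{C^k}\le\beta^C\|\psi\|_{C^k}$. Therefore $\nabla_xY\equiv0$ implies $Y\equiv\int Y\zeta\dd x$, a distribution that depends only on $t$. In the same way, $\nabla_{t,x}Y\equiv0$ implies that $Y$ is equivalent to a constant.

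By \eqref{e:cubic} and \eqref{e:Hminus},
\[
\nabla\gamma\equiv0,\qquad\nabla b+\nabla b^T+\partial_t\gamma\,I\equiv0,\qquad\partial_tb+\nabla\alpha\equiv0,\qquad\partial_t\alpha+\phi\,\partial_t\gamma-b\cdot\nabla\phi\equiv0 .
\]
The first relation gives $\gamma\equiv\gamma_0(t)$. The second spatial derivatives of $b$ are combinations of first derivatives of $\nabla b+\nabla b^T$, so they are negligible. Hence
\[ b\equiv-\tfrac12\gamma_0'x+A(t)\times x+b_0(t),\qquad b_0=\int b\,\zeta\dd x. \]
The curl of the third relation gives $A'\equiv0$, and then $\alpha\equiv\alpha_0(t)+\frac14\gamma_0''|x|^2-b_0'\cdot x$. The fourth relation becomes
\begin{equation}\label{e:relation}
\alpha_0'+\tfrac14\gamma_0'''|x|^2+\tfrac12\gamma_0'(2\phi+x\cdot\nabla\phi)-A\cdot(x\times\nabla\phi)-b_0''\cdot x-b_0\cdot\nabla\phi\equiv0 .
\end{equation}

Let $\psi_1,\dots,\psi_{12}$ be the functions \eqref{e:twelve}. By (A3), their Taylor polynomials of some finite order $d$ are independent. For a unit vector $\xi\in\R^{12}$, it follows that
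\[ \Big(\int\Big|\sum_j\xi_j\psi_j\Big|^2\zeta\dd x\Big)^{1/2}\ge cr^d-Cr^{d+1}\gtrsim r^d . \]
The inverse of the matrix $\Gamma_{ij}=\int\psi_i\psi_j\zeta\dd x$ is thus bounded by a power of $\beta$. Testing \eqref{e:relation} in $x$ against the dual functions $\zeta\sum_j(\Gamma^{-1})_{ij}\psi_j$, we see that each of its coefficients is negligible. In particular, $\alpha_0'$, $\gamma_0'$, $A$ and $b_0$ are negligible. We conclude that
\begin{equation}\label{e:weak}
U\equiv(\bar\alpha,0,\bar\gamma)\qquad\text{for some constants }\bar\alpha,\bar\gamma .
\end{equation}

\medskip\noindent\textbf{Step 2: $U$ does not oscillate at small scales.}
Let $\chi\in C_c^\infty(\cC)$ equal one on $(\frac12,\frac52)\times B_{2r}$, with $|\nabla_{t,x}\chi|\lesssim1/r$. Let $\tilde U=\chi(\alpha+\gamma\phi,b,\gamma)$, so that $\tilde U$ lists the coefficients of $\chi q$ in the basis $1,v,|v|^2/2$. By \eqref{e:Hminus}, the coefficients of $(\partial_t+v\cdot\nabla_x)(\chi q)$ have the form $h_0+\operatorname{div}_{t,x}h_1$ in $\R^4$, now with $\|h_0\|_{L^2}\le\beta^Ca$ and $\|h_1\|_{L^2}\le\beta^C\Delta$. Here $h_0$ contains the force term and the derivatives of $\chi$.

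Let $\xi=(\xi_0,\xi')$ be the Fourier variable dual to $(t,x)$. Multiplication by $\xi_0+v\cdot\xi'$ is injective on polynomials in $v$ when $\xi\ne0$. By homogeneity and compactness of the unit sphere,
\[ |\xi|\,|\widehat{\tilde U}|\lesssim|\hat h_0|+|\xi||\hat h_1| . \]
Since $|e^{iy\cdot\xi}-1|\le\min(2,|y||\xi|)$, Plancherel's theorem bounds the increments of $\tilde U$. As $\phi$ is Lipschitz, the same bound holds for $\chi U$:
\begin{equation}\label{e:increments}
\|(\chi U)(\cdot+y)-\chi U\|_{L^2(\R^4)}\le\beta^{C_2}(|y|a+\Delta)\qquad\text{for }|y|\le r.
\end{equation}

Let $U_\ell$ be the mollification of $U$ in $(t,x)$ at scale $\ell=\beta^{-C_2-2}$. By \eqref{e:increments}, $\|U-U_\ell\|_{L^2(\cC')}\le\beta^{-2}a+\beta^{C_2}\Delta$. By \eqref{e:weak}, $|U_\ell-(\bar\alpha,0,\bar\gamma)|\le\beta^C\Delta$ in $\cC'$. Together with the bound on $g^\perp$, these inequalities prove the lemma.
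\end{proof}

\begin{prop}\label{p:trend}
There is a $p\ge6$ such that, if $\beta_*$ is large and \eqref{e:conditional} holds, then $\cN(T)<\beta(T)^p\eps(T)$.
\end{prop}

\begin{proof}
In this proof, $\beta$, $\eps$, $M$, $W$, $K$ and $L$ are frozen at time $T$. Suppose that $\cN(T)=a:=\beta^p\eps$. On the interval $I=[\max(0,T-3),T]$, define
\[ h=F-M,\qquad h_<=\one_{H<D}h,\qquad h_>=h-h_<,\qquad g=e^{\beta H/2}h_< . \]
By Lemma \ref{l:slow}, the parameters of the Maxwellian vary by $O(\beta^4\eps^2)$ on $I$. Hence $|h|\le2W$, and $\|g(s)\|_{L^2}$ differs from $\cN(s)$ by at most $\eps$. Also $\beta(s)^p\eps(s)\le a+\eps$. Thus
\begin{equation}\label{e:gbounds}
\|g(T)\|_{L^2}=a,\qquad\|g(s)\|_{L^2}\le a+2\eps,\qquad|g|\lesssim\beta^5ae^{-\beta H/4}+\beta^4\eps .
\end{equation}

The set $\{H<D\}\cap\cO$ is bounded and invariant under the flow, so the boundary condition does not act on $g$ directly. We have $(\partial_t+\cT+L)g=S$ in $I\times\cO$, where
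\[ S=e^{\beta H/2}\Big(\one_{H<D}\big(Kh_>+Q(h,h)\big)-\one_{H\ge D}Kh_<\Big). \]
By Lemma \ref{l:barrier}(a), $|h_>|\lesssim W_2+W_3$ and $|h_<|\lesssim W_1+W_2$. Lemmas \ref{l:gain} and \ref{l:barrier}(a) then bound both terms containing $K$ by $C\beta W_2$, on the sets where they appear. By Lemma \ref{l:barrier}(b), the quadratic term is $o(1)W_2$ on $\{H<D\}$. Therefore $|S|\lesssim\beta^5\eps$. The point is that this exponent does not depend on $p$.

The function $g$ is Lipschitz along trajectories, and the flow preserves measure. Using \eqref{e:gap}, we get
\begin{equation}\label{e:energy}
\frac12\frac{\mathrm d}{\mathrm dt}\|g\|_{L^2}^2+c\beta\iint_{\cO}e^{-\beta\phi}|g^\perp|^2\dd x\dd v\le C\beta^5\eps\|g\|_{L^2}.
\end{equation}
It follows that
\begin{equation}\label{e:glower}
\|g(s)\|_{L^2}\ge a-C\beta^5\eps\ge a/2\qquad\text{for all }s\in I.
\end{equation}
If $T\le3$, this contradicts \eqref{e:initial}. So $T>3$, and we translate time so that $I=[0,3]$.

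Integrating \eqref{e:energy} and using \eqref{e:gbounds}, we find
\[ \int_0^3\iint_{\cO}e^{-\beta\phi}|g^\perp|^2\dd x\dd v\dd t\lesssim\beta^4\eps a=\beta^{4-p}a^2 . \]
Lemma \ref{l:rigidity} therefore applies with $\Delta=\beta^{C_3-p/2}a$, where $C_3$ does not depend on $p$. We fix $p=2(C_1+C_3)+6$. We obtain a function $m=(\bar\alpha+\bar\gamma H)e^{-\beta H/2}$ such that
\begin{equation}\label{e:gm}
\|g-m\|_{L^2(\cC'\times\R^3)}\le2a/\beta .
\end{equation}
In particular, $\|m\|_{L^2(B_r\times\R^3)}\lesssim a$. Since $r\sqrt\beta\to\infty$, Laplace's method gives $|\bar\alpha|+|\bar\gamma|/\beta\lesssim\beta^{3/2}a$ and $\|m\|_{L^2(\cO)}\lesssim a$.

At the final time, $h$ has zero mass and energy. By \eqref{e:slow}, its mass and energy are $O(\beta^2\eps^2)$ throughout $I$. Those of $h_>$ are $O(\beta^4\eps^2)$. Hence
\begin{equation}\label{e:orth}
\Big|\iint_{\cO}gm\dd x\dd v\Big|\lesssim\beta^7\eps^2a=o(1)a^2 .
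\end{equation}
Finally, \eqref{e:r} and \eqref{e:gbounds} show that the $L^2$ norm of $g(s)$ on $(\Omega\setminus B_r)\times\R^3$ is $o(1)a$. We write $g^2=gm+g(g-m)$ and split the second term according to whether $x\in B_r$. By \eqref{e:gm} and \eqref{e:orth},
\[ \int_1^2\|g(s)\|_{L^2}^2\dd s=o(1)a^2 . \]
This contradicts \eqref{e:glower}.
\end{proof}

\subsection{A lower bound for the evaporation rate}

\begin{lemma}\label{l:lower}
Assume \eqref{e:conditional}, with $\beta_*$ large. Then $J_0(t)\gtrsim\beta^{-3/2}\eps^2$ for $\tau_*\le t\le T$.
\end{lemma}

\begin{proof}
Let $\beta=\beta(t)$, and let $x_*$ be given by Lemma \ref{l:brake}. Consider the points $(x,v)\in\Sigma_+$ with
\[ |x-x_*|\le\beta^{-1/2},\qquad|v|\le\beta^{-1/2},\qquad v\cdot n\ge\tfrac12\beta^{-1/2}. \]
They form a set of measure at least $c\beta^{-3}$ for $v\cdot n\dd S\dd v$, and $M\approx\beta^3\eps^2$ along their trajectories. It suffices to show that $F(t,x,v)\gtrsim\beta^{3/2}\eps^2$ at each of them.

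The backward trajectory lies in $\Omega$ for $0<\tau\le\tau_*$. Indeed, $\phi(X_\tau)$ has a positive derivative at $\tau=0$. Its second derivative $\nabla^2\phi\,V\cdot V-|\nabla\phi|^2$ is negative for $|\tau|\le c$. For the remaining times, the trajectory is $O(\beta^{-1/2})$-close to a compact arc in $\Omega$.

Since $\phi(X_{-\tau_*})\lesssim1/\beta$, there is a first $\tau_1\in(0,\tau_*)$ with $\beta\phi(X_{-\tau_1})=2\log\beta$. For $\tau\le\tau_1$, we have $\nu[F]\le\nu+\nu[W]\lesssim\beta^{-1/2}$ along the trajectory. The loss term thus costs at most a constant factor, and
\begin{equation}\label{e:lowerduhamel}
F(t,x,v)\gtrsim\int_{\tau_1-1/\beta}^{\tau_1}Q^+(F,F)(t-\tau,Z_{-\tau})\dd\tau .
\end{equation}

On this interval, $e^{-\beta\phi}\approx\beta^{-2}$ and $|V_{-\tau}|^2/2=D+o(1)$. We keep only the collisions with $|v_*|\le\beta^{-1/2}$ and $|\sigma\cdot V_{-\tau}|\le|V_{-\tau}|/4$. For these, both $v'$ and $v_*'$ have energy at most $5D/8+o(1)$. On $\{H\le3D/4\}$ we have $W=o(1)M$, so
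\[ F(v')F(v_*')\ge\tfrac14M(v')M(v_*')=\tfrac14M(V_{-\tau})M(v_*). \]
Hence $Q^+(F,F)\gtrsim\beta^{3/2}e^{-\beta\phi}M(V_{-\tau})\approx\beta^{5/2}\eps^2$. We conclude by \eqref{e:lowerduhamel}.
\end{proof}

\section{Global solutions and their concentration}

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix $p$ as in Proposition \ref{p:trend}, and then take $\beta_*$ large. Proposition \ref{p:short} gives a unique maximal mild solution. Let $T$ be the supremum of the times up to which it exists and satisfies \eqref{e:conditional}. This set of times contains $0$, by \eqref{e:initial}.

Suppose that $T<\infty$. By \eqref{e:slow}, $\beta$ is bounded on $[0,T)$, and then so is $F/w$. Thus the solution extends beyond $T$. Along trajectories,
\[ (\partial_t+\cT+\nu[F])f=Q^+(F,F)-\nu[F]M-\partial_tM . \]
Near time $T$, the right side is bounded by a constant multiple of $w$, by Lemma \ref{l:gain}(a). It is therefore bounded by a multiple of $W$, and so is $\partial_tW$. These constants may depend on the solution. It follows that $|f|/W$ grows at a bounded rate along trajectories, uniformly in $z$. Also, $\cN$ is continuous.

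By continuity along trajectories, \eqref{e:conditional} holds on the closed interval $[0,T]$. Propositions \ref{p:upper} and \ref{p:trend} give $|f(T)|\le W(T)/2$ and $\cN(T)<\beta^p\eps$. On trajectories that enter $\Omega$ after time $T$, the function $|f|$ starts from $M\le W/2$. So \eqref{e:conditional} persists for a short time after $T$, which is a contradiction. The solution is global, and \eqref{e:conditional} holds for all time.

By \eqref{e:flux}, \eqref{e:betaprime} and Lemmas \ref{l:slow} and \ref{l:lower},
\[ \beta^{1/2}e^{-\beta D}\lesssim\beta'\lesssim\beta^4e^{-\beta D}\qquad\text{for a.e. }t\ge\tau_* . \]
Integrating, we get $\beta^{1/2}t\lesssim e^{\beta D}\lesssim\beta^4t$ for large $t$. This gives \eqref{e:law}, and \eqref{e:close} follows from $|f|\le W$.

The lower bound on $N_\infty$ comes from \eqref{e:mass} and \eqref{e:beta0}. For any fixed $\delta>0$, \eqref{e:trace} shows that the part of $J_1$ due to $|v|\ge\delta$ is exponentially smaller than the lower bound of Lemma \ref{l:lower}. Hence $J_1/J_0\to D$ as $t\to\infty$. Since $E(t)\to0$, we conclude that
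\[ N(t)-N_\infty=\int_t^\infty J_0\dd s\sim\frac{E(t)}D\sim\frac{3N_\infty}{D\beta(t)}\sim\frac{3N_\infty}{\log t}. \qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main2}]
Along a harmonic trajectory, $\phi(X_\tau)=\frac12\sum_iE_i(1+\cos(2\omega_i\tau+\theta_i))$, where $E_i$ is the energy in the $i$-th direction. The frequencies are distinct, so this function is constant only if every $E_i$ vanishes. Thus (A1) and (A2) hold.

Assumption (A3) was used only to analyze \eqref{e:relation}. By uniqueness, $F(t)$ is even in $z$, and so is the function $g$ in Proposition \ref{p:trend}. Then $b$ is odd in $x$, and $b_0=0$ because $\zeta$ is even. Only the first six functions in \eqref{e:twelve} remain in \eqref{e:relation}. They are $1$, $|x|^2$, $4\phi$ and $(\omega_j^2-\omega_i^2)x_ix_j$ for $i<j$, up to sign. These are linearly independent, so the proof applies with six functions in place of twelve.
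\end{proof}

\begin{remark}\label{r:example}
The same computations justify the example $\phi=\sum_i(\frac12\omega_i^2x_i^2+\delta x_i^4)$. The six even functions in \eqref{e:twelve} have independent Taylor polynomials of order two. The six odd ones span the same space as $x_i$ and $x_i^3$. This gives (A3). If (A2) failed for a sequence $\delta\to0$, the corresponding trajectories would have bounded energy. A subsequence would converge to a harmonic trajectory with constant potential energy $D$, which does not exist.
\end{remark}

\begin{proof}[Proof of Corollary \ref{c:dirac}]
By \eqref{e:laplace} and \eqref{e:law}, the three statements hold for $M(t)$. They carry over to $F(t)$ by \eqref{e:close}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:general}]
Suppose that $F\le A\vv^{-5}$ for all time. Then $\nu[F]$ and $Q^+(F,F)$ are bounded by $C_A\vv$. Along a subsequence, the translates $F_j=F(j+\cdot)$ converge weak-$*$ on $(0,1)\times\cO$ to a function $G$. By \eqref{e:mass}, $G$ has positive mass.

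We use the averaging lemma of \cite{DL} in the following form. If $F_j$ is bounded in $L^2_{loc}$, and $(\partial_t+v\cdot\nabla_x)F_j=h_j+\operatorname{div}_v\tilde h_j$ with $h_j,\tilde h_j$ bounded in $L^2_{loc}$, then $\int F_j\psi(v)\dd v$ is precompact in $L^2_{loc}$ for each $\psi\in C_c^\infty$. It follows that $F_j(v)F_j(v_*)$ converges weakly to $G(v)G(v_*)$. We can pass to the limit in the weak form of $Q$, and obtain $(\partial_t+\cT)G=Q(G,G)$. Thus $G$ is Lipschitz along almost every trajectory, and its derivative vanishes almost everywhere on $\{G=0\}$. This means that
\begin{equation}\label{e:support}
Q^+(G,G)=0\quad\text{a.e. on }\{G=0\}.
\end{equation}

A trajectory with $E_*<H<R$ leaves $\Omega$ within unit time, and meanwhile $F$ decreases along it by at most a factor $C_{A,R}$. Therefore
\[ \iint_{E_*<H<R}F(t)\dd x\dd v\le C_{A,R}\int_t^{t+1}J_0\dd s\to0\qquad\text{as }t\to\infty . \]
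Hence $G=0$ on $\{H>E_*\}$.

We finish with Carleman's spreading argument. Choose $(t,x)$ at which \eqref{e:support} holds and $G(t,x,\cdot)$ is nonzero with compact support. For any two points of this support, the sphere having them as a diameter lies in the support of $Q^+(G,G)$, and hence in that of $G$. So the support contains a sphere, with center $v_0$ and radius $\rho>0$. Applying the same rule to $v_0+\rho e_1$ and $v_0+\rho e_2$, for all orthonormal pairs $e_1,e_2$, we see that it contains the concentric sphere of radius $\sqrt2\rho$. Iterating this contradicts compactness.
\end{proof}

\end{document}
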